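\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[paperwidth=7.5in,paperheight=10.5in,margin=.875in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textit{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ur}{u_{ref}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Steady plane flow past a spinning obstacle at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Navier-Stokes equations outside a planar obstacle, with an impermeable wall and a non-zero velocity at infinity. We first show that this problem of J.~Leray has a solution at every Reynolds number if the wall velocity is close to that of a fast enough circulating potential flow. The basic example is a spinning circular cylinder, for which the required spin ratio stays bounded as the Reynolds number grows. We then prove that the force on the obstacle is the Kutta-Joukowski lift up to an exponentially small error, and that the solutions converge to a potential flow when the viscosity vanishes. For the cylinder we justify the circulation law predicted by M.B.~Glauert in 1957. The proof relies on a linearization around potential flows whose circulation is left free.
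\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the steady flow of a viscous incompressible fluid past a planar obstacle:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
(u\cdot\nabla)u+\nabla p&=\Delta u,&&\text{in }\Omega,\\
\dv u&=0,&&\text{in }\Omega,\\
u&=u^*,&&\text{on }\partial\Omega,\\
u&\to u_\infty,&&\text{at infinity}.
\end{aligned}
\right.
\end{equation}
Here $\Omega$ is the exterior of a smooth Jordan curve, $u^*$ is tangent to $\partial\Omega$ and $u_\infty\neq0$. The viscosity equals one, so that $|u_\infty|$ measures the Reynolds number. J.~Leray \cite{Leray} constructed solutions with finite Dirichlet integral by exhausting $\Omega$ with bounded domains, and left open whether they satisfy the last condition. His solutions are now known to be bounded \cite{KPR1}. When $u^*=0$ they are non-trivial \cite{Amick,KPR2}, and they have the right limit if $u_\infty$ is small \cite{KR1}. We refer to \cite{KR2,KZ} for the latest estimates. The existence theorem of R.~Finn and D.R.~Smith \cite{FS} requires $u^*-u_\infty$ to be small, which for a tangent $u^*$ again means a small Reynolds number. To our knowledge, no solution to \eqref{NS} with an impermeable wall has been constructed at large Reynolds number.

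For $u_\infty=0$, a different approach is available outside a disk. M.~Hillairet and P.~Wittwer \cite{HW} perturbed the rotating flow $\mu x^\perp/|x|^2$. Fast rotation was then studied in \cite{GHM} and large flux in \cite{Higaki}. Z.~Guo and M.~Hillairet \cite{GH} combined rotation and flux, and showed that Hamel's non-uniqueness persists under perturbation. We borrow the idea on which \cite{HW,GH} rest:
\begin{itemize}
\item[i)] around a potential flow, the linearized vorticity equation is a pure convection-diffusion equation, whose non-zero angular modes decay fast when the rotation is fast;
\item[ii)] the zero mode behaves differently, and one handles it by treating the circulation of the potential flow as a free parameter.
\end{itemize}

The case of a rotating wall with $u_\infty\ne0$ is the classical setting of the Magnus effect. In 1957, M.B.~Glauert \cite{Glauert} and D.W.~Moore \cite{Moore} studied a rapidly rotating cylinder in a uniform stream by formal expansions, see also \cite{Wood}. They predicted a potential flow outside a boundary layer with closed streamlines, a lift given by the Kutta-Joukowski formula and a negligible drag. Layers of this type have since been constructed \cite{DIN} and justified in disks and annuli \cite{FGLT,PZZ}, but these works involve no stream at infinity.

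To state our results, we denote by $\ur[u_\infty,m]$ the field in $\Omega$ which is divergence-free, curl-free, tangent to $\partial\Omega$, tends to $u_\infty$, and has circulation $2\pi m$. We set $H=\ur[0,1]$ and $d(x)={\rm dist}(x,\partial\Omega)$. Our existence result is:

\begin{theorem}\label{thm1}
There is a constant $C_0$, depending only on $\Omega$, with the following property. Let $u_\infty\neq0$, let $b\in C^\infty(\partial\Omega)$ be a tangent field, and let $\mu\in\R$ satisfy
\begin{equation}\label{cond}
|\mu|\ge C_0(1+\eps),\qquad\text{where }\ \eps:=|u_\infty|+\|b\|_{C^2(\partial\Omega)}.
\end{equation}
Then \eqref{NS} with $u^*=\mu H+b$ has a solution $(u,p)$, smooth in $\overline\Omega$, such that $\nabla u\in L^2(\Omega)$ and $u\to u_\infty$ uniformly. Moreover, there is $m\in\R$ with $|m-\mu|\le C_0\eps$ and
\begin{equation}\label{point}
|u(x)-\ur[u_\infty,m](x)|\le C_0\,\eps\Big(e^{-\sqrt{|\mu|}\,d(x)/C_0}+|\mu|^{-1/2}\Big),\qquad\forall\,x\in\Omega .
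\end{equation}
\end{theorem}

Outside the unit disk we have $H=x^\perp/|x|^2$, so that $b=0$ corresponds to a cylinder in rigid rotation with the no-slip condition. For $|u_\infty|\ge1$, condition \eqref{cond} then holds as soon as the spin ratio $|\mu|/|u_\infty|$ exceeds $2C_0$, whatever the Reynolds number.

Let $n$ be the unit normal pointing into the fluid and $\tau=n^\perp$. The force on the obstacle is
\[
{\bf F}=\int_{\partial\Omega}(\nabla u+\nabla u^{\top}-p\,{\rm I})\,n\dd s .
\]

\begin{theorem}\label{thm2}
If $C_0$ is large enough, the solution of {\bf Theorem \ref{thm1}} has the following properties, where $\ur=\ur[u_\infty,m]$ and $\gamma=\eps/|\mu|+|\mu|^{-1/2}$.
\begin{itemize}
\item[i)] The force satisfies $|{\bf F}+2\pi m\,u_\infty^\perp|\le|u_\infty|\,e^{-\sqrt{|\mu|}/4}$.
\item[ii)] The circulation satisfies
$\big|\int_{\partial\Omega}(u^*-\ur)\cdot\tau\,|\ur|^2\dd s\big|\le C_0\,\gamma\,\eps\mu^2$.
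\item[iii)] If $\Omega$ is the exterior of the unit disk and $b=0$, then
\[
\left|\frac m\mu-1+3\frac{|u_\infty|^2}{\mu^2}\right|\le C_0\,\gamma\,\frac{|u_\infty|^2}{\mu^2}.
\]
\end{itemize}
\end{theorem}

By i), the drag is exponentially small, so that d'Alembert's paradox holds for these viscous flows to all orders. Item iii) is the leading correction in Glauert's formula. Since \eqref{cond} is uniform in the Reynolds number, we can also pass to the inviscid limit.

\begin{theorem}\label{thm3}
Let $C_0$ be large enough, and fix $u_\infty\neq0$ and a smooth tangent field $b$ with $|u_\infty|+\|b\|_{C^2}\le1/(2C_0)$. For $0<\nu\le1/(2C_0)$, the stationary Navier-Stokes system with viscosity $\nu$, wall velocity $H+b$ and limit $u_\infty$ has a solution $u^\nu$ with the following property. There is $m_*\in\R$ such that, as $\nu\to0$, $u^\nu$ converges to $\ur[u_\infty,m_*]$ uniformly on $\{d\ge d_0\}$ for every $d_0>0$, and the force converges to $-2\pi m_*u_\infty^\perp$.
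\end{theorem}

The stream changes the geometry of \cite{HW,GH}. Streamlines are closed only up to a distance of order $|\mu|/|u_\infty|$. Farther away there are a stagnation point and a wake. We therefore split the vorticity into two parts.

The first part lives in the region of closed streamlines. There we use the stream function and the potential of $\ur$ as coordinates, following J.~Boussinesq \cite{Bou}. The linearized equation then has constant coefficients and is solved mode by mode as in \cite{GH}. The estimates are uniform in $\mu$ because we measure the vorticity in $L^1$ across the layer, as is done for the unsteady problem in \cite{Maekawa,NN}.

The second part solves a problem in the whole plane, with a force that is exponentially small in $\sqrt{|\mu|}$. We treat it in the anisotropic spaces of \cite[Chapter XII]{Galdi}. The linear operator is not close to the Oseen operator, but an enstrophy identity shows that its inverse is polynomially bounded, and this suffices. The circulation $m$ is fixed last, by the zero mode of the no-slip condition.

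Our results have two limitations. Firstly, Leray's problem for a wall at rest remains open, and our constant $C_0$ is not explicit. Secondly, we claim neither uniqueness nor stability.

We prove {\bf Theorem \ref{thm1}} in {\bf Section \ref{sec2}}, and {\bf Theorems \ref{thm2}} and {\bf \ref{thm3}} in {\bf Section \ref{sec3}}. The estimates on the coordinates, the stream functions and the whole-plane problem are given in two appendices.

\section{Existence theory}\label{sec2}

We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and identify $\R^2$ with $\mathbb C$. Let $f$ be the conformal map from $\{|z|>1\}$ onto $\Omega$ with $f'(\infty)>0$. It is smooth up to the boundary and $f'$ does not vanish there. After a dilation, a rotation and a reflection, we may assume that $f'(\infty)=1$, $u_\infty=Ue_1$ with $U>0$, and $\mu>0$. The constants below are not affected by rotations. Then $\ur=\ur[u_\infty,m]=\nabla^\perp\psi_{ref}$, where
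\[
\psi_{ref}(f(z))=m\log|z|-U\,\Im(z+1/z).
\]
For the moment $m\in[\mu/2,2\mu]$ is a parameter and $\delta=U/m$. With a small absolute constant $c_0$, we set
\[
\beta=\frac{\sqrt\mu}4,\qquad T=\log\frac{c_0\mu}U,\qquad\Lambda=\mu e^T,\qquad\eta=e^{-\beta T/4}.
\]
The letters $c,C,N$ denote positive constants which depend only on $\Omega$ and may change between lines. If $C_0$ is large, then $T\ge4$, $\beta\ge8$ and $\max(U,1/U)\le\Lambda$. Since $\log\Lambda\le T\log\mu$, we also have for any given $N$, provided $C_0$ is large:
\begin{equation}\label{small}
\Lambda^N\eta\le1,\qquad e^{-\beta(T-1)}\le\eta^3 .
\end{equation}

\subsection{Reformulation of the equations}

A divergence-free field $u$ with vorticity $\omega$ solves the momentum equation if and only if
\begin{equation}\label{rot}
\omega u-\nabla\omega=\nabla^\perp\Phi
\end{equation}
for a single-valued function $\Phi$, and then $p=\Phi-|u|^2/2$. If $u=\nabla^\perp\psi$, this relation between $\omega,\psi,\Phi$ is conformally invariant. We use the following coordinates, constructed in {\bf Appendix \ref{appA}}. Here $\T=\R/2\pi\mathbb Z$.

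\begin{lemma}\label{lemcoord}
There is a holomorphic $2\pi i$-periodic function $h$ on $\{|\Re\sigma|<T+4\}$, smooth in $m$, such that $\ell(\sigma)=\sigma+h(\sigma)$ solves $\ell+2i\delta\cosh\ell=\sigma$. For $\sigma=t+i\vt$ with $|t|\le T+3$,
\[
h(-\bar\sigma)=-\overline{h(\sigma)},\qquad|h^{(j)}(\sigma)|\le C_j\delta e^{|t|}\quad(j\ge0),\qquad|h|+|h'|\le1/10 .
\]
The map $x=f(e^{\ell(\sigma)})$ sends $[0,T+3]\times\T$ conformally onto a collar of $\partial\Omega$, on which $\psi_{ref}=mt$. If $\rho=|{\rm d}x/{\rm d}\sigma|^2$, then $e^{-2t}\rho\ge c$, and each derivative of $e^{-2t}\rho$ is bounded by a constant depending only on $\Omega$ and on its order.
\end{lemma}

We put $\rho_0=\rho(0,\cdot)$. For functions of $\vt$, an index $n$ denotes the Fourier coefficient and $\langle\cdot\rangle$ the mean value. We look for $u=\ur+\nabla^\perp\phi$ with $\phi=0$ on $\partial\Omega$. The remaining boundary condition is
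\begin{equation}\label{wall}
\phi_t(0,\cdot)=k:=\sqrt{\rho_0}\,u^*\cdot\tau-m=\mu-m+\tilde k,\qquad\tilde k=\mu\,\Re h'(i\vt)+\sqrt{\rho_0}\,b\cdot\tau,
\end{equation}
because $\sqrt{\rho_0}\,H\cdot\tau=\partial_t\Re\ell$.

Fix a smooth cut-off $\chi(t)$, a translate of a fixed profile, which equals $1$ for $t\le T-1$ and $0$ for $t\ge T$. Let $\tilde\chi(t)=\chi(t-1)$. Functions supported in the collar are extended by zero. Our unknowns are a function $w(t,\vt)$ on $(0,\infty)\times\T$ and a divergence-free field $v=\nabla^\perp\psi_v$ on $\R^2$. They determine
\[
\omega=\chi w+\curl v,\qquad\phi=\phi^{in}+\phi^{out},\qquad\phi^{out}=\psi_v-\Theta_v .
\]
Here $\phi^{in}$ is the bounded solution to $\Delta\phi^{in}=\chi w$ in $\Omega$ which vanishes on $\partial\Omega$, and $\Theta_v$ is the bounded harmonic function in $\Omega$ equal to $\psi_v$ on $\partial\Omega$. We set $v^H=\nabla^\perp\Theta_v$.

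We define two linear operators $\mathcal M$ and $\mathcal E$ by
\[
(\mathcal Mw)_n=\int_0^\infty e^{-|n|t}w_n(t)\dd t,\qquad\phi^{in}_t(0,\cdot)=-\rho_0\,(\mathcal Mw+\mathcal Ew).
\]
Then \eqref{wall} reads $\mathcal Mw=g$, where
\[
g=-\mathcal Ew+\rho_0^{-1}\big(\phi^{out}_t(0,\cdot)-k\big).
\]
The inner system contains only the non-zero modes of this condition:
\begin{equation}\label{inner}
\left\{
\begin{aligned}
mw_\vt-w_{tt}-w_{\vt\vt}&=\mathcal N:=\tilde\chi\,(\phi_\vt w_t-\phi_tw_\vt)+\tilde\chi'\phi_\vt w,\\
(\mathcal Mw)_n&=g_n,\qquad\forall\,n\neq0 .
\end{aligned}
\right.
\end{equation}
The outer system is posed in $\R^2$:
\begin{equation}\label{outer}
-\Delta v+U\partial_1v+(\curl v)B^\perp+\nabla\varpi=\mathcal R,\qquad\dv v=0,
\end{equation}
with
\begin{align*}
B&=(\ur+\nabla^\perp\phi^{in}){\bf 1}_\Omega-Ue_1,\\
\mathcal R&=-(v\cdot\nabla)v+(\curl v)(v^H)^\perp{\bf 1}_\Omega+w\nabla^\perp\chi-\Pi\nabla\chi,\\
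\Pi(t,\cdot)&=-\int_t^\infty\big((m+\tilde\chi\phi_t)w-w_\vt\big)(s,\cdot)\dd s .
\end{align*}
The field $B$ is divergence-free in $\R^2$, since $\ur+\nabla^\perp\phi^{in}$ is tangent to $\partial\Omega$. The zero mode is left as a scalar equation for $m$:
\begin{equation}\label{zero}
\mathcal Z:=\langle\mathcal Mw-g\rangle=0 .
\end{equation}

\subsection{Function spaces}

\begin{definition}
For functions on $\T$, let $\|a\|_{A^j}=\sum_n(1+|n|)^j|a_n|$. The spaces $X$ and $X_0$ consist of the real functions on $(0,\infty)\times\T$ with finite norms
\[
\|w\|_X=\int_0^\infty e^{\beta t}\big(\|w\|_{A^1}+\beta^{-1}\|w_t\|_{A^0}\big)\dd t,\qquad
\|F\|_{X_0}=\int_0^\infty e^{\beta t}\|F\|_{A^0}\dd t .
\]
We set $Z=L^{6/5}(\R^2)\cap L^6(\R^2)$. The space $Y$ consists of the divergence-free fields on $\R^2$ for which $\|v\|_Y=\|v\|_{Y_0}+\|\nabla^2v\|_{6}$ is finite, where
\[
\|v\|_{Y_0}=\|v\|_6+\|v_2\|_3+\|\nabla v\|_2+\|\partial_1v\|_{6/5}+\|\nabla^2v\|_{6/5}.
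\]
For stream functions we write
$[\phi]=\sup_{0\le t\le T+1}\big(\|\phi_t\|_{A^0}+\sqrt\mu\,\|\phi_\vt\|_{A^0}\big)$.
\end{definition}

The spaces $A^j$ are algebras. By Bernstein's theorem they contain $C^{j,\alpha}(\T)$ for $\alpha>1/2$. In particular $\|\tilde k\|_{A^1}\le C\eps$. Elements of $X$ are continuous and bounded. Since $Y\subset W^{2,6}\subset C^{1,2/3}$, elements of $Y$ tend to zero uniformly at infinity. The next lemma is proved in {\bf Appendix \ref{appA}}.

\begin{lemma}\label{lemstream}
For $w\in X$ and $v\in Y$, we have:
\begin{gather}
[\phi^{in}]\le C\|w\|_X,\qquad\|\mathcal Ew\|_{A^1}\le C\mu^{-1/2}\|w\|_X,\label{s1}\\
|\nabla\phi^{in}(x)|\le\frac{C\|w\|_X}{1+|x|}\Big(e^{-c\sqrt\mu\,d(x)}+\mu^{-1/2}\Big),\label{s2}\\
|v^H(x)|\le\frac{C\|v\|_Y}{(1+|x|)^2},\qquad[\phi^{out}]+\|\phi^{out}_t(0,\cdot)\|_{A^1}\le\Lambda^N\|v\|_Y.\label{s3}
\end{gather}
\end{lemma}

The source terms satisfy
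\begin{equation}\label{sources}
\|\mathcal N\|_{X_0}\le C[\phi]\,\|w\|_X,\qquad
\|\mathcal R\|_Z\le C\|v\|_Y^2+\Lambda^N\eta^3\,(1+[\phi])\,\|w\|_X .
\end{equation}
The first bound is immediate from the definitions. For the second, we write $(v\cdot\nabla)v=v_1\partial_1v+v_2\partial_2v$. Its $L^{6/5}$ norm is at most $\|v\|_\infty\|\partial_1v\|_{6/5}+\|v_2\|_3\|\nabla v\|_2$, and its $L^6$ norm is at most $\|v\|_\infty\|\nabla v\|_6$. The term with $v^H$ is handled by \eqref{s3}. Finally, $\|\nabla\chi\|_Z\le Ce^T$, and for $t\ge T-1$ we have by \eqref{small}:
\[
|w|\le\beta\eta^3\|w\|_X,\qquad|\Pi|\le C(\mu+[\phi])\,\eta^3\|w\|_X .
\]
All terms in $\mathcal N$ and $\mathcal R$ are linear or bilinear in $(w,v)$, so the same computations bound differences.

\begin{lemma}\label{lemequiv}
If $(w,v)\in X\times Y$ solves \eqref{inner}, \eqref{outer} and \eqref{zero}, then $u=\ur+\nabla^\perp\phi$ is a smooth solution to \eqref{NS}, with $\nabla u\in L^2(\Omega)$ and $u\to u_\infty$ uniformly.
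\end{lemma}

\begin{proof}
The first equation of \eqref{inner} says that $\partial_tj^t+\partial_\vt j^\vt=0$, where
\[
j^t=-\tilde\chi\phi_\vt w-w_t,\qquad j^\vt=(m+\tilde\chi\phi_t)w-w_\vt .
\]
By definition $\Pi_t=j^\vt$. Hence $\Pi_\vt+j^t$ does not depend on $t$. Its Fourier coefficients are integrable in $t$, so it vanishes:
\begin{equation}\label{Pi}
j^t=-\Pi_\vt .
\end{equation}
By conformal invariance, $wu-\nabla w=\nabla^\perp\Pi$ on the support of $\chi$, where $\tilde\chi=1$. With $\omega^o=\curl v$, it follows that
\[
\omega u-\nabla\omega=\nabla^\perp(\chi\Pi)+J,\qquad J=\omega^ou-\nabla\omega^o-\Pi\nabla^\perp\chi-w\nabla\chi .
\]
In $\Omega$ we have $u=Ue_1+B+v-v^H$. Moreover,
\[
\nabla^\perp\omega^o=\Delta v,\qquad\omega^oe_1^\perp=\partial_1v-\nabla v_1,\qquad\omega^ov^\perp=(v\cdot\nabla)v-\nabla|v|^2/2 .
\]
So \eqref{outer} gives $J^\perp=-\nabla(\varpi+Uv_1+|v|^2/2)$, and \eqref{rot} holds.

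The boundary condition \eqref{wall} follows from \eqref{inner} and \eqref{zero}. Since $\omega$ is bounded, $u\in W^{1,q}_{loc}(\overline\Omega)$ for all $q<\infty$, and smoothness is classical. Near infinity, $u-v$ is a harmonic field tending to $u_\infty$. Together with $v\in Y$, this gives the last two claims.
\end{proof}

\subsection{Analysis of the linearized problems}

We begin with the inner problem.

\begin{proposition}\label{propin}
For $F\in X_0$ and real $g\in A^1$, there is a unique $w=\mathcal S(F,g)\in X$ such that
\[
mw_\vt-w_{tt}-w_{\vt\vt}=F,\qquad(\mathcal Mw)_n=g_n\quad\forall\,n\ne0 .
\]
It satisfies
\begin{equation}\label{linin}
\|w\|_X\le C\big(\|g\|_{A^1}+\mu^{-1}\|F\|_{X_0}\big),\qquad\|w_0\|_X\le C\mu^{-1}\|F\|_{X_0}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\|\cdot\|_\beta$ be the norm of $L^1(e^{\beta t}{\rm d}t)$.

\emph{The case $n\neq0$.} Let $\zeta_n=\sqrt{n^2+inm}$, with positive real part. Since $m\in[\mu/2,2\mu]$, we have
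\[
|\zeta_n|^2\ge|n|m,\qquad|n|\le|\zeta_n|\le C\beta|n|,\qquad\Re\zeta_n\ge|\zeta_n|/\sqrt2\ge2\beta .
\]
In particular $\Re\zeta_n-\beta\ge|\zeta_n|/3$. The only decaying solution is $w_n=W_n+c_ne^{-\zeta_nt}$, where
\[
W_n(t)=\frac1{2\zeta_n}\int_0^\infty e^{-\zeta_n|t-s|}F_n(s)\dd s,\qquad
c_n=(\zeta_n+|n|)\Big(g_n-\int_0^\infty e^{-|n|t}W_n\dd t\Big).
\]
Young's inequality gives $|\zeta_n|^2\|W_n\|_\beta+|\zeta_n|\|W_n'\|_\beta\le6\|F_n\|_\beta$. We also have $\|c_ne^{-\zeta_nt}\|_\beta\le6(|g_n|+\|W_n\|_\beta)$. Therefore
\[
(1+|n|)\|w_n\|_\beta+\beta^{-1}\|w_n'\|_\beta\le C|n|\big(|g_n|+|\zeta_n|^{-2}\|F_n\|_\beta\big)\le C\big(|n||g_n|+\mu^{-1}\|F_n\|_\beta\big).
\]

\emph{The case $n=0$.} No homogeneous solution decays, so $w_0(t)=-\int_t^\infty(s-t)F_0(s)\dd s$. Then $\|w_0\|_\beta+\beta^{-1}\|w_0'\|_\beta\le2\beta^{-2}\|F_0\|_\beta$. We conclude by summing over $n$.
\end{proof}

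For the outer problem we allow a polynomial loss. The proof is in {\bf Appendix \ref{appB}}.

\begin{proposition}\label{propout}
Let $\Lambda\ge2$ and $\max(U,1/U)\le\Lambda$. Let $B$ be divergence-free in $\R^2$ with $|B(x)|\le\Lambda^2/(1+|x|)$. For every $G\in Z$, there is a unique $v=\mathcal O_BG\in Y$ such that $-\Delta v+U\partial_1v+(\curl v)B^\perp-G$ is a gradient. There holds $\|v\|_Y\le\Lambda^N\|G\|_Z$, with an absolute constant $N$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm1}}

Let $L\ge1$ be a constant to be chosen, and $I=[\mu-L\eps,\mu+L\eps]$. We equip $X\times Y$ with the norm
\[
\|(w,v)\|=\max\big(\|w\|_X,\ \eta^{-2}\|v\|_Y\big),
\]
and we work in the closed ball of radius $r=C_1L\eps$. The constants are chosen in the order $C_1$, $L$, $C_0$. In particular we may assume that $r\le\mu$ and $I\subset[\mu/2,2\mu]$.

\medskip

{\bf Step 1: fixed point for given $m\in I$.} On the ball, {\bf Lemma \ref{lemstream}} and \eqref{small} give $|B|\le C\mu/(1+|x|)$ and
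\begin{equation}\label{phib}
[\phi]\le C\|(w,v)\|,\qquad[\phi^{out}]+\|\phi^{out}_t(0,\cdot)\|_{A^1}\le\eta\,\|(w,v)\| .
\end{equation}
We can thus define a map $(w,v)\mapsto(\hat w,\hat v)$ by
\[
\hat w=\mathcal S(\mathcal N,g),\qquad\hat v=\mathcal O_B\mathcal R .
\]
From \eqref{s1}, \eqref{sources}, \eqref{linin} and {\bf Proposition \ref{propout}}, and since $\eta\le\mu^{-1/2}$, we get
\[
\|\hat w\|_X\le C'L\eps+C\Big(\frac r\mu+\mu^{-1/2}\Big)r,\qquad\|\hat v\|_Y\le\Lambda^N\eta^3r .
\]
We take $C_1=2C'$. By \eqref{cond} and \eqref{small}, the ball is stable when $C_0$ is large.

Consider two points of the ball, labelled $a$ and $b$, at distance $D$. The same estimates give $\|\hat w^a-\hat w^b\|_X\le C(r/\mu+\mu^{-1/2})D$. Moreover,
\[
\hat v^a-\hat v^b=\mathcal O_{B^a}\big(\mathcal R^a-\mathcal R^b-(\curl\hat v^b)(B^a-B^b)^\perp\big).
\]
By \eqref{s2}, the norm of $B^a-B^b$ in $L^3\cap L^\infty$ is at most $CD$. Hence $\|\hat v^a-\hat v^b\|_Y\le\Lambda^N\eta^3D$. For $C_0$ large the map is a contraction with constant $1/2$. Its fixed point solves \eqref{inner}--\eqref{outer}. By \eqref{linin}, it satisfies
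\begin{equation}\label{bounds}
\|w\|_X\le r,\qquad\|w_0\|_X\le Cr^2/\mu,\qquad\|v\|_Y\le\eta^2r .
\end{equation}

\medskip

{\bf Step 2: continuity in $m$.} The spaces, the ball and the cut-off profiles do not depend on $m$. It is therefore enough to check that $(\hat w,\hat v)$ and $\mathcal Z$ are continuous in $m$ for fixed $(w,v)$.

The coordinates, $\rho$ and $k$ are smooth in $m$. So is the kernel in formula \eqref{phiin} below. Hence $\mathcal Ew$ and $\phi^{in}$ are continuous in the norms of \eqref{s1}. The function $\phi^{out}$ is of class $C^{2,2/3}$ in $x$. Its expression in the variables $(t,\vt)$ is thus continuous in $m$ with values in $C^{2,3/5}$, which controls the norms of \eqref{s3}. The operator $\mathcal S$ is strongly continuous in $m$, by its explicit form and dominated convergence in $n$.

Finally, $\chi w$ and the last two terms of $\mathcal R$, seen as functions of $x$, are supported in a fixed compact set and are uniformly continuous in $(x,m)$. So $\mathcal R$ is continuous in $Z$ and $B$ is continuous in $L^3\cap L^\infty$. The identity used in Step 1 gives the continuity of $\hat v$.

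\medskip

{\bf Step 3: choice of $m$.} At the fixed point, \eqref{s1}, \eqref{phib} and \eqref{bounds} yield
\begin{equation}\label{Zest}
\big|\mathcal Z(m)-\langle k/\rho_0\rangle\big|\le C\Big(\frac r\mu+\mu^{-1/2}\Big)r .
\end{equation}
There is $C_2$, independent of $L$, such that $\langle1/\rho_0\rangle\ge1/C_2$ and $|\langle\tilde k/\rho_0\rangle|\le C_2\eps$. We take $L=\max(1,3C_2^2)$, and then $C_0$ so large that the right-hand side of \eqref{Zest} is at most $C_2\eps$. By \eqref{wall}, we obtain
\[
\mathcal Z(\mu-L\eps)>0>\mathcal Z(\mu+L\eps).
\]
Thus $\mathcal Z$ vanishes at some $m\in I$, and {\bf Lemma \ref{lemequiv}} provides the solution. Since $u-\ur=\nabla^\perp\phi^{in}+v-v^H$, the bound \eqref{point} follows from \eqref{s2}, \eqref{s3} and \eqref{bounds}. This ends the proof.

\section{Force and circulation of the steady solutions}\label{sec3}

We keep the solution and the notation of {\bf Section \ref{sec2}}. From now on $L$ is fixed, so that $r\le C\eps$. We prove three propositions.

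\begin{proposition}\label{propforce}
There holds $|{\bf F}+2\pi mUe_2|\le U\eta$.
\end{proposition}

\begin{proposition}\label{propdisk}
If $f(z)=z$ and $b=0$, then $\mu-m=3U^2/m+O(\gamma U^2/\mu)$.
\end{proposition}

\begin{proposition}\label{proplimit}
If $\mu\to\infty$ while $U/\mu$ and $b/\mu$ are fixed, then $m/\mu$ converges. The limit does not depend on the choice of the zero $m\in I$ of $\mathcal Z$.
\end{proposition}

Let us first deduce the theorems. Item i) of {\bf Theorem \ref{thm2}} follows from {\bf Proposition \ref{propforce}}, since $\eta\le e^{-\beta}$. On $\partial\Omega$ we have $|\ur|=m/\sqrt{\rho_0}$ and ${\rm d}s=\sqrt{\rho_0}\dd\vt$. Hence
\[
\int_{\partial\Omega}(u^*-\ur)\cdot\tau\,|\ur|^2\dd s=2\pi m^2\langle k/\rho_0\rangle,
\]
and ii) follows from \eqref{Zest}. Item iii) is a restatement of {\bf Proposition \ref{propdisk}}.

For {\bf Theorem \ref{thm3}}, we apply {\bf Theorem \ref{thm1}} with $\mu=1/\nu$ and the data $u_\infty/\nu$, $b/\nu$, which satisfy \eqref{cond}. The field $u^\nu=\nu u$ solves the system with viscosity $\nu$, and the corresponding force is $\nu^2{\bf F}$. We conclude with \eqref{point} and {\bf Propositions \ref{propforce}} and {\bf \ref{proplimit}}.

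\subsection{Proof of Proposition \ref{propforce}}

Choose $R=Ce^T$ so that the region $\{|x|\ge R/2\}$ lies in $\Omega$ and does not meet the support of $\chi$. Since $u\cdot n=0$ on $\partial\Omega$, conservation of momentum gives
\begin{equation}\label{flux}
{\bf F}=\int_{|x|=R}\big((\nabla u+\nabla u^\top-p\,{\rm I})e_r-(u\cdot e_r)u\big)\dd s .
\end{equation}
In this region $u=u_P+v$, where $u_P=\ur+\nabla^\perp\phi^{in}-v^H$ is a potential flow with $|u_P|\le C\mu$. Because $\phi^{in}$ and $\Theta_v$ are bounded and harmonic there,
\[
u_P=Ue_1+m\,x^\perp/|x|^2+O(|x|^{-2})\qquad\text{as }|x|\to\infty .
\]
We also have $\omega=\curl v$ there. By \eqref{rot}, the $L^6$ norm of $\nabla\Phi$ on this region is at most $C\mu\|v\|_Y$. By Morrey's inequality, $p$ differs on the circle $\{|x|=R\}$ from a constant minus $|u_P|^2/2$ by at most $\Lambda^N\|v\|_Y$.

Replacing $(u,p)$ by $(u_P,-|u_P|^2/2)$ thus changes \eqref{flux} by at most $\Lambda^N\|v\|_Y$. This is at most $U\eta$, by \eqref{small} and \eqref{bounds}. The new pair solves the Navier-Stokes equations, so the new integral does not depend on the radius. Letting the radius tend to infinity, we find
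\[
-mU\int_0^{2\pi}(\sin\theta\,e_r+\cos\theta\,e_\theta)\dd\theta=-2\pi mUe_2 .
\]
This ends the proof.

\subsection{Proof of Proposition \ref{propdisk}}

Here $\eps=U$ and $\rho=e^{2t}|e^h(1+h')|^2$. By {\bf Lemma \ref{lemcoord}},
\[
\sqrt{\rho_0}=1+h'(i\vt)=1+2\delta\sin\vt+O(\delta^2)\quad\text{in }A^1,\qquad\langle k\rangle=\mu-m,
\]
and, for all $t\geq 0$,
\begin{equation}\label{rho}
\|\rho\chi-1\|_{A^1}\le C(\delta+t)e^{3t},\qquad\|\rho\chi-\rho_0-(e^{2t}\chi-1)\|_{A^0}\le C\delta te^{3t}.
\end{equation}
We also have $\|w_0\|_X\le C\delta U$ by \eqref{bounds}, and $\eta\le\delta^2$ by \eqref{small}.

The divergence theorem gives $\langle\phi^{in}_t(0,\cdot)\rangle=-\int_0^\infty\langle\rho\chi w\rangle\dd t$. Averaging \eqref{wall} and using \eqref{phib} and \eqref{rho}, we obtain
\begin{equation}\label{mum}
\mu-m=-\int_0^\infty w_0\dd t-\int_0^\infty\langle(\rho_0-1)w\rangle\dd t+O(\gamma\delta U).
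\end{equation}
In particular $|\mu-m|\le C\delta U$. Consequently $g=-2U\sin\vt+O(\gamma U)$ in $A^1$. With $\zeta=\sqrt{1+im}$, {\bf Proposition \ref{propin}} gives
\[
\|w-w^*\|_X\le C\gamma U,\qquad w^*=-2U\,\Im\big((1+\zeta)e^{i\vt-\zeta t}\big).
\]
Since $\int_0^\infty w^*\dd t=-2U\sin\vt+O(\gamma U)$, the second integral in \eqref{mum} equals $-4\delta U+O(\gamma\delta U)$.

For the first integral, we average \eqref{Pi} to get $w_0'=-\langle\tilde\chi\phi_\vt w\rangle$. Hence
\[
\int_0^\infty w_0\dd t=\int_0^\infty t\,\langle\tilde\chi\phi_\vt w\rangle\dd t .
\]
The bounded solution to $\phi^*_{tt}+\phi^*_{\vt\vt}=w^*$ which vanishes at $t=0$ is
\[
\phi^*=2U\,\Im\Big(e^{i\vt}\,\frac{e^{-t}-e^{-\zeta t}}{\zeta-1}\Big).
\]
Formulas \eqref{phiin}--\eqref{Kest} below, with \eqref{phib} and \eqref{rho}, show that
\[
\|\phi_\vt-\phi^*_\vt\|_{A^0}\le C\gamma U\mu^{-1/2}e^t\qquad\text{for }t\le T+1 .
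\]
Therefore, up to an error $O(\gamma U^2/\mu)$, the first integral equals
\[
\int_0^\infty t\,\langle\phi^*_\vt w^*\rangle\dd t=-2U^2\,\Re\left[i\,\frac{\bar\zeta+1}{\zeta-1}\Big(\frac1{(1+\bar\zeta)^2}-\frac1{(\zeta+\bar\zeta)^2}\Big)\right]=\frac{U^2}m\big(1+O(m^{-1/2})\big).
\]
Thus $\mu-m=-\delta U+4\delta U+O(\gamma\delta U)$, as claimed.

\subsection{Proof of Proposition \ref{proplimit}}

Set $y=\sqrt\mu\,t$, $w=\mu^{3/2}W(y,\vt)$ and $m=\mu M$. The numbers $T$ and $r/\mu$ are now fixed, and $M$ ranges over a fixed compact interval. The functions $\rho_0$ and $k/\mu$ depend on $M$ but not on $\mu$. The norm
\[
\|W\|:=\mu^{-1}\|w\|_X=\int_0^\infty e^{y/4}\big(\|W\|_{A^1}+4\|W_y\|_{A^0}\big)\dd y
\]
does not depend on $\mu$ either.

For $\|W\|\le r/\mu$, put $\Xi=-\rho_0\int_0^\infty\min(y,s)W(s,\cdot)\dd s$. Let $\mathcal T_MW=\hat W$ be the decaying solution to the Prandtl problem
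\[
M\hat W_\vt-\hat W_{yy}=\Xi_\vt W_y-\Xi_yW_\vt,\qquad\int_0^\infty\hat W_n\dd y=-\Big(\frac k{\mu\rho_0}\Big)_n\quad\forall\,n\ne0 .
\]
The proof of {\bf Proposition \ref{propin}} applies to this problem, with exponents $\sqrt{inM}$.

Let $\mu\to\infty$ and $M\to M_*$, with $W$ fixed. We claim that the rescaled first component of the map of Step 1 converges to $\mathcal T_{M_*}W$, uniformly in $v$. Indeed, the contributions of $\mathcal E$ and $\phi^{out}$ disappear by \eqref{s1} and \eqref{phib}. In \eqref{phiin}, the kernel $\sqrt\mu\,\Gamma_n(y/\sqrt\mu,s/\sqrt\mu)$ tends to $\min(y,s)$, its $y$-derivative converges for $s\neq y$, and $\mathcal K$ vanishes at $t=0$. So $\mu^{-1/2}\phi^{in}$ and its first derivatives in $(y,\vt)$ converge in $A^0$ to those of $\Xi$, for each $y$. The derivatives stay bounded by \eqref{s1}, so the rescaled nonlinearity converges by dominated convergence. Finally $\zeta_n/\sqrt\mu\to\sqrt{inM_*}$, so $\mathcal S$ converges mode by mode, with the uniform bounds of {\bf Proposition \ref{propin}}. This proves the claim.

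It follows that $\mathcal T_{M_*}$ is a contraction of the ball with constant $1/2$, and that the fixed points of Step 1 converge to its fixed point $W^{M_*}$. Moreover $\mathcal Z/\mu\to\mathcal Z_*(M_*)$, where
\[
\mathcal Z_*(M)=\int_0^\infty W^M_0\dd y+\Big\langle\frac k{\mu\rho_0}\Big\rangle .
\]
So every limit point of $m/\mu$ is a zero of $\mathcal Z_*$. It remains to see that this zero is unique.

By the linear estimate, $\mathcal T_MW$ is Lipschitz in $M$ with constant $C$, and hence so is $W^M$. We have
\[
\int_0^\infty W_0^M\dd y=-\frac12\int_0^\infty y^2\,\langle\Xi^M_\vt W^M_y-\Xi^M_yW^M_\vt\rangle\dd y .
\]
This expression is quadratic in $W^M$, so its Lipschitz constant in $M$ is $O(\eps/\mu)$. By \eqref{wall}, the derivative of the second term of $\mathcal Z_*$ is $-\langle1/\rho_0\rangle+O(\eps/\mu)$. For $C_0$ large, $\mathcal Z_*$ is therefore strictly decreasing. This ends the proof.

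\appendix

\section{Proofs of Lemmas \ref{lemcoord} and \ref{lemstream}}\label{appA}

\begin{proof}[Proof of Lemma \ref{lemcoord}]
We solve $h=-2i\delta\cosh(\sigma+h)$ in the disk $|h|\le1$. Since $\delta\le2c_0e^{-T}$, this is a contraction for $|\Re\sigma|<T+4$ if $c_0$ is small. The solution is holomorphic in $\sigma$ and smooth in $m$, and $|h|\le2\delta e^{|t|+1}$. Periodicity and symmetry follow from uniqueness, and the bounds on derivatives from Cauchy's estimates.

The map $\ell$ is injective modulo $2\pi i$, since $\ell\mapsto\ell+2i\delta\cosh\ell$ is a left inverse. As $\Re h=0$ for $t=0$, we have $|\Re\ell-t|\le|t|/10$. With $z=e^\ell$, we get $\psi_{ref}=m\,\Re(\ell+2i\delta\cosh\ell)=mt$. Finally, $\rho=e^{2t}|f'(e^\ell)e^h(1+h')|^2$. The function $f'(e^\ell)$ is bounded away from zero and has bounded derivatives on $\{\Re\ell\ge0\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemstream}]
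In the variable $\ell=\log z$, the Dirichlet Green function of $\Omega$ which is bounded at infinity is
\[
\frac1{2\pi}\log\Big|\sinh\frac{\ell-\ell'}2\Big/\sinh\frac{\ell+\bar\ell'}2\Big| .
\]
By the symmetry of $h$, it equals the same expression in $(\sigma,\sigma')$ plus
\[
\mathcal K(\sigma,\sigma')=\kappa(\sigma,\sigma')-\kappa(\sigma,-\bar\sigma'),\qquad
\kappa(\sigma,\sigma')=\frac1{2\pi}\log\Big|\sinh\frac{\ell(\sigma)-\ell(\sigma')}2\Big/\sinh\frac{\sigma-\sigma'}2\Big| .
\]
Write $\sigma'=s+i\vt'$ and $F=\rho\chi w$. For $0\le t\le T+1$ we obtain
\begin{equation}\label{phiin}
\phi^{in}=-\sum_ne^{in\vt}\int_0^\infty\Gamma_n(t,s)F_n(s)\dd s+\int_0^\infty\!\!\int_\T\mathcal K(\sigma,\sigma')F(s,\vt')\dd\vt'\dd s,
\end{equation}
where $\Gamma_0=\min(t,s)$ and $\Gamma_n=(e^{-|n||t-s|}-e^{-|n|(t+s)})/(2|n|)$ for $n\neq0$. These kernels satisfy
\begin{equation}\label{Gest}
0\le\Gamma_n\le s,\qquad|\partial_t\Gamma_n|\le|n|s\,{\bf 1}_{s<t}+{\bf 1}_{s>t},\qquad\partial_t\Gamma_n(0,s)=e^{-|n|s}.
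\end{equation}

To bound $\mathcal K$, put $a=(\sigma-\sigma')/2$ and $a'=(h(\sigma)-h(\sigma'))/2$. By periodicity we may assume that $|\Im a|\le\pi/2$. For $|t|,|s|\le T+3$ we then have
\[
|a'|\le C\delta e^{\max(|t|,|s|)}\min(1,|a|),\qquad|\coth a|\le C/\min(1,|a|).
\]
The quotient in $\kappa$ is holomorphic in both variables and equals $\cosh a'+\coth a\sinh a'$. It is thus $1+O(\delta e^{\max(|t|,|s|)})$, which is close to $1$ if $c_0$ is small. We apply Cauchy's estimates to its logarithm. Since $\mathcal K$ vanishes for $s=0$, we find
\begin{equation}\label{Kest}
|\nabla_\sigma^j\mathcal K|\le C_j\,s\,\delta e^{\max(t,s)}\le C_js,\qquad0\le t,s\le T+1 .
\end{equation}

Now $\|F(s)\|_{A^1}\le Ce^{2s}\|w(s)\|_{A^1}$, and $se^{(2-\beta)s}\le C/\beta$. Hence \eqref{phiin}--\eqref{Kest} give, for $t\le T+1$,
\[
\|\phi^{in}\|_{A^1}\le C\beta^{-1}\|w\|_X,\qquad\|\phi^{in}_t\|_{A^0}\le C\big(\beta^{-1}+e^{-(\beta-2)t}\big)\|w\|_X .
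\]
This proves the first bound in \eqref{s1}. It also proves \eqref{s2} for $t\le T+1$, since $t\ge c\min(d,1)$. Outside the support of $\chi$, the function $\phi^{in}$ is harmonic and bounded. It is then at most $C\beta^{-1}\|w\|_X$ by the maximum principle, and interior gradient estimates complete the proof of \eqref{s2}.

Let $P_s$ be the Fourier multiplier $e^{-|n|s}$. By \eqref{phiin} and \eqref{Gest},
\[
\rho_0\,\mathcal Ew=\int_0^\infty\big([P_s,\rho_0]w+P_s((\rho\chi-\rho_0)w)\big)\dd s-\int_0^\infty\!\!\int_\T\partial_t\mathcal K|_{t=0}\,F\dd\vt'\dd s .
\]
Since $|e^{-|n|s}-e^{-|n'|s}|\le s|n-n'|$, the commutator has norm at most $s\|\rho_0\|_{A^2}$ on $A^1$. We also have $\|\rho\chi-\rho_0\|_{A^1}\le Cse^{2s}$. With \eqref{Kest}, we get
\[
\|\mathcal Ew\|_{A^1}\le C\int_0^\infty se^{2s}\|w\|_{A^1}\dd s\le C\beta^{-1}\|w\|_X .
\]

It remains to prove \eqref{s3}. Normalize $\psi_v$ to vanish at a point of $\partial\Omega$. Its trace is then bounded in $C^{2,2/3}(\partial\Omega)$ by $C\|v\|_Y$. Schauder estimates and the expansion of $\Theta_v$ at infinity bound $\|v^H\|_{C^{1,2/3}}$ and $(1+|x|)^2|v^H|$ by $C\|v\|_Y$. So $\nabla\phi^{out}$ is bounded in $C^{1,2/3}(\overline\Omega)$ by $C\|v\|_Y$. Passing to the variables $(t,\vt)$ costs a fixed power of $e^T$, and Bernstein's theorem concludes the proof.
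\end{proof}

\section{Proof of Proposition \ref{propout}}\label{appB}

Let $\mathbb P$ be the Leray projection, which is bounded on $Z$. We set
\[
\mathcal L_Bv=-\Delta v+U\partial_1v+\mathbb P\big((\curl v)B^\perp\big).
\]
Since $B\in L^3\cap L^\infty$, this operator is bounded from $Y$ to $\mathbb PZ$. Constants are absorbed in powers of $\Lambda\ge2$.

\paragraph{\em The case $B=0$.}
We use the estimate for the Oseen system in the plane, \cite[Theorem VII.4.1]{Galdi} with $q=6/5$. It states that for $U=1$ and $G\in L^{6/5}(\R^2)$, there is a divergence-free solution to $\mathcal L_0v=\mathbb PG$ with $\|v\|_{Y_0}\le C\|G\|_{6/5}$. This solution is unique in $L^6$, because the symbol $|\xi|^2+i\xi_1$ vanishes only at the origin. By scaling, we have for general $U$:
\begin{equation}\label{oseen}
\|v\|_{Y_0}\le\Lambda^{N_0}\|\mathcal L_0v\|_{6/5},
\end{equation}
with an absolute $N_0$. If $G\in Z$, the equation gives successively $\nabla^2v\in L^2$, $\nabla v\in L^6$ and $\nabla^2v\in L^6$. So $\mathcal L_0:Y\to\mathbb PZ$ is an isomorphism.

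\paragraph{\em The general case.}
Let $v\in Y$ satisfy $\mathcal L_Bv=\mathbb PG$. Then $\omega=\curl v$ belongs to $H^1(\R^2)$ and solves
\[
-\Delta\omega+\dv\big(\omega(Ue_1+B)\big)=\curl G .
\]
We multiply by $\omega$. The drift is bounded and divergence-free, so it does not contribute, whatever its size:
\begin{equation}\label{enstrophy}
\|\nabla\omega\|_2\le\|G\|_2\le\|G\|_Z .
\end{equation}

Let $R\ge1$. Write $B=\nabla^\perp\Psi$, with $\Psi$ vanishing at a point of the circle $\{|x|=R\}$. Then $|\Psi|\le C\Lambda^2$ for $R\le|x|\le2R$. Take a cut-off $\chi_R$ equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$, with $|\nabla\chi_R|\le C/R$. The field $B'=\nabla^\perp(\chi_R\Psi)$ satisfies
\[
\|B'\|_3\le C\Lambda^2,\qquad\|B-B'\|_3\le C\Lambda^2R^{-1/3}.
\]
Let $\bar\omega$ be the mean of $\omega$ on $\{|x|<2R\}$. Since $\bar\omega B'^\perp$ is a gradient,
\[
\mathbb P(\omega B^\perp)=\mathbb P\big(\omega(B-B')^\perp+(\omega-\bar\omega)B'^\perp\big).
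\]
We now combine \eqref{oseen}, \eqref{enstrophy} and the inequalities of H\"older and Poincar\'e:
\[
\|v\|_{Y_0}\le C\Lambda^{N_0+2}\big(R\|G\|_Z+R^{-1/3}\|v\|_{Y_0}\big).
\]
Choosing for $R$ a large fixed power of $\Lambda$, we absorb the last term and get $\|v\|_{Y_0}\le\Lambda^N\|G\|_Z$. The Calder\'on-Zygmund and Sobolev inequalities then give
\[
\|\nabla^2v\|_6\le C\big(\|G\|_6+\Lambda^2\|\omega\|_{H^1}\big)\le\Lambda^N\|G\|_Z .
\]
The same a priori estimate holds with $B$ replaced by $\lambda B$, uniformly in $\lambda\in[0,1]$. By the method of continuity, $\mathcal L_B$ is an isomorphism. This ends the proof.

\end{document}
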